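\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools,microtype}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\wdim}{w.dim}
\DeclareMathOperator{\fd}{fd}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\rad}{rad}
\newcommand{\ot}{\otimes^{\mathbb{L}}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\Fbb}{\mathbb{F}}
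\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\afrak}{\mathfrak{a}}
\newcommand{\bfrak}{\mathfrak{b}}
\newcommand{\cfrak}{\mathfrak{c}}
\newcommand{\kfrak}{\mathfrak{k}}
\newcommand{\mfrak}{\mathfrak{m}}
\newcommand{\pfrak}{\mathfrak{p}}
\newcommand{\qfrak}{\mathfrak{q}}

\begin{document}

\title[Weak global dimension of perfectoid rings]{Finiteness of the weak global dimension of perfectoid rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bhatt and Scholze showed that perfections of algebras of finite type over a perfect field have finite global dimension.
We prove an analogue for perfectoid rings in every characteristic.
If $\Spa(R,R^+)$ is an affinoid perfectoid space of dimension $d$, then $R$ and $R^+$, regarded as rings without topology, have weak global dimension at most $2d+2$.
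We obtain similar bounds for completed absolute integral closures, and for power series rings in any number of variables over perfect valuation rings.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The \textit{weak global dimension} $\wdim A$ of a ring $A$ is the supremum of the integers $i$ such that $\Tor_i^A(M,N)\neq 0$ for some $A$-modules $M$ and $N$.
For a noetherian local ring it is finite exactly when the ring is regular.
In characteristic $p$, this homological trace of a singularity disappears once we invert the Frobenius map.

\begin{theorem}[{\cite[Remark 11.6]{BS17}}]\label{intro:BS}
The perfection of an algebra of finite type over a perfect field of characteristic $p$ has finite global dimension, and hence finite weak global dimension.
\end{theorem}

Asgharzadeh has extended this to perfections of noetherian local rings \cite[\S 8]{Asg26}.
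Perfectoid rings are the analytic counterparts of perfect rings, and one may ask whether those of finite dimension are regular in the same sense.
Some particular modules over them are known to have finite flat dimension, for instance the quotient by the radical of a finitely generated ideal containing $p$; see \cite{BIM19} and \cite[\S 2]{AI26}.
To our knowledge, finiteness for all modules was unknown even for the perfectoid Tate algebra $K\langle T^{1/p^\infty}\rangle$ in one variable.

The obstacle is the completion.
A perfectoid ring need not be coherent, its finitely generated ideals need not be closed, and $\Tor$ groups are not determined by reduction modulo $p$.
Completion really does change the weak global dimension.
For a valuation ring $V$ of rank one, the polynomial ring $V[T]$ has weak global dimension $2$, while Aouichaoui, Jones and Wang \cite{AJW26}, continuing \cite{JS74}, show that $\wdim V[[T]]>2$ whenever $V[[T]]$ is not coherent.

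Our main theorem answers the question.

\begin{theorem}\label{intro:main}
Let $\Spa(R,R^+)$ be an affinoid perfectoid space whose underlying topological space has Krull dimension $d<\infty$.
Then
$$\wdim R\leq \wdim R^+\leq 2d+2.$$
\end{theorem}

No finiteness or completeness is imposed on the modules, and $R$ may have characteristic $0$.
In particular, every $R$-algebra has finite Tor-dimension, and every bounded pseudo-coherent complex of $R$-modules is perfect.
Both statements are immediate from the theorem.

We deduce Theorem \ref{intro:main} from a statement about integral perfectoid rings.
Let $A\neq 0$ be perfectoid and derived complete with respect to a finitely generated ideal $J$ containing $p$.
Write $\rad(A)$ for the Jacobson radical, and put
\begin{equation}\label{eq:delta}
\delta(A,J)=\sup_I \dim \Sigma_I,\qquad \Sigma_I=\Proj\bigoplus_{k\geq 0}I^k/\rad(A)I^k,
\end{equation}
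where $I$ runs over the finitely generated ideals containing a power of $J$.
Thus $\delta(A,J)$ is at most the supremum of the dimensions of the special fibres of admissible blow-ups.
It depends only on the quotients $A/J^k$, so it can be computed before completing.

\begin{theorem}\label{intro:general}
In this situation, $\wdim A\leq 2\delta(A,J)+2$.
\end{theorem}

\begin{corollary}\label{intro:cor}
\begin{enumerate}
\item
Let $R$ be a noetherian domain of finite dimension, and let $J\neq 0$ be an ideal containing $p$.
Then the $J$-adic completion of an absolute integral closure of $R$ has weak global dimension at most $2\dim R$.
\item
Let $V$ be a perfect valuation ring of characteristic $p$, of arbitrary rank.
Then $\wdim V[[T_1,\ldots,T_e]]\leq 2e+2$ for every $e\geq 1$.
\end{enumerate}
\end{corollary}

The plan of the proof is to bound $\Tor$ groups after base change to valuation rings, and then to descend the bound.
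Each step has a difficulty.

The first is that we must bound the flat dimension of arbitrary valuation rings over $A$, including those in which $p$ is a unit.
These come from non-closed prime ideals and are not points of the adic spectrum.
We handle them with the following result.

\begin{theorem}\label{intro:approx}
Suppose that $d=\delta(A,J)$ is finite.
For $f_1,\ldots,f_m\in A$ and $0<s<1$, there are $g_0,\ldots,g_d\in A^\flat$ such that
$$\max_i|f_i|\leq \max_j|g_j^\sharp|\leq \max_i|f_i|^s$$
for every multiplicative non-archimedean seminorm $|\cdot|\colon A\to[0,1]$ with $|J|<1$.
\end{theorem}

The usual approximation lemma for perfectoid rings gives no information where the $f_i$ are smaller than a fixed power of $p$.
Theorem \ref{intro:approx} holds all the way to their common zero locus, and the number of the $g_j$ does not depend on $m$.
Combined with a division theorem, it allows us to replace $(f_1,\ldots,f_m)$ by an ideal generated by fractional monomials in the $g_j^\sharp$.
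Such an ideal has a short flat resolution.

The second difficulty is that a cover by valuation rings is far from flat, and the complexes to be descended are not yet known to be bounded.
Let $F$ be the fibre of such a cover of $A^\flat$.
We bound the flat dimension of $(F[1])^{\otimes k}$ independently of $k$ (Theorem \ref{thm:uniform}).
This bound survives untilting and $p$-adic completion, and it shows that every complex of $A$-modules is detected by a fixed finite part of the \v{C}ech nerve.

\begin{remark}
Descendable maps are due to Mathew \cite{Mat16}.
The technique of passing from a uniform bound on tensor powers modulo a pseudo-uniformizer to descent over the complete ring was used for faithfully flat maps by Mathew \cite{Mat22} and Mikami \cite[\S\S 2, 4]{Mik22}.
Our monomial ideals are the angular powers of Gabber and Ramero \cite{GR}, who prove statements related to Proposition \ref{prop:angular} and Lemma \ref{lem:null}.
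A Brian\c{c}on--Skoda theorem for integral closures of ideals in perfectoid rings appears in \cite{MMRS25}.
Proposition \ref{prop:skoda} differs from it in assuming only a pointwise inequality, and its proof follows the Koszul argument for Skoda's theorem in \cite[\S 9.6]{Laz04}.
\end{remark}

\subsection*{Outline of the paper}
Section 1 recalls facts on perfectoid rings and computes the flat dimension of angular powers.
Section 2 treats covers of perfect rings.
Section 3 contains Theorem \ref{intro:approx} and the division theorem.
Theorem \ref{intro:general} is proved in Section 4.
In Section 5 we estimate $\delta$ and deduce Theorem \ref{intro:main} and Corollary \ref{intro:cor}.

\subsection*{Convention}
\begin{itemize}
\item
We fix a prime $p$, and $q$ ranges over its powers.
Rings are commutative.
Ideals and tensor products are never completed unless we say so.
\item
Complexes are indexed homologically.
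A complex $X\in\Dcal(A)$ is \textit{$n$-truncated} if $H_i(X)=0$ for $i>n$.
We write $\fd_AX\leq n$ if $X\ot_AN$ is $n$-truncated for every module $N$.
\item
The condition $\fd_A\leq n$ is stable under filtered colimits, retracts, extensions and finite limits in $\Dcal(A)$, in particular under kernels of surjections.
If a ring $A'$ acts $A$-linearly on a module $M$ and $L$ is a flat $A'$-module, then $\fd_A(M\otimes_{A'}L)\leq\fd_AM$ by Lazard's theorem.
\item
A \textit{seminorm} on a ring is a multiplicative non-archimedean seminorm with values in $[0,1]$.
\item
Tuples are finite.
For a tuple $g=(g_i)$ we write $(g)$ for the ideal it generates, $g^a$ for the tuple $(g_i^a)$, and $|g|$ for $\max_i|g_i|$.
\end{itemize}

\section{Review of perfectoid rings}

\subsection{Untilting and descent}
We use perfectoid rings in the sense of \cite[Definition 3.5]{BMS18}.
They include the perfect $\Fbb_p$-algebras, which we call perfect rings.
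A perfectoid ring $A$ equals $W(A^\flat)/\xi$, where $\xi=[\xi_0]+pu$ with $u$ a unit, and $A^\flat$ is $\xi_0$-adically complete.
The image of $[g]$ in $A$ is denoted by $g^\sharp$.
We have $\xi_0^\sharp A=pA$ and $A/p=A^\flat/\xi_0$.

\begin{proposition}[{\cite[Lemma 3.16]{BS17}, \cite[\S 2.1]{CS24}}]\label{prop:facts}
\begin{enumerate}
\item
If $Q$ and $Q'$ are perfect algebras over a perfect ring $P$, then $Q\ot_PQ'=Q\otimes_PQ'$.
\item
Perfectoid rings are reduced.
\item
Let $Q$ be a perfect $A^\flat$-algebra.
Then $\xi$ is a non-zero-divisor in $W(Q)$, and $Q^\sharp\coloneqq W(Q)/\xi$ is perfectoid.
Its tilt is the $\xi_0$-adic completion of $Q$.
\item
If this $Q$ is a $\xi_0$-adically complete valuation ring, then $Q^\sharp$ is a valuation ring with the same value group and residue field.
Its fraction field is algebraically closed if that of $Q$ is.
\end{enumerate}
\end{proposition}

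In a perfect ring, an element killed by $a^2$ is killed by $a$.
Hence the derived $a$-completion of a perfect ring is the classical one, and it is perfect.
By induction, the derived completion of a perfect ring along a finitely generated ideal is a perfect ring.

A ring map $P\to Q$ is a \textit{v-cover} if every map from $P$ to a valuation ring extends to $Q$ after a faithfully flat extension of the valuation ring.
It is an \textit{arc-cover} if the same holds for valuation rings of rank at most one.
We write $Q^\bullet$ for the \v{C}ech nerve, so that $Q^j=Q^{\otimes_P(j+1)}$.
For a map of perfect rings we have
\begin{equation}\label{eq:tot}
\fib(P\to\Tot_mQ^\bullet)\simeq\fib(P\to Q)^{\otimes(m+1)},
\end{equation}
with the derived tensor power on the right \cite[Proposition 2.14]{MNN17}.
The map is \textit{descendable} if the pro-object $\{\Tot_mQ^\bullet\}_m$ is constant with value $P$ \cite[Proposition 3.20]{Mat16}.
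In that case $P$ is a retract of some $\Tot_mQ^\bullet$.

\begin{theorem}[Bhatt--Scholze]\label{thm:descent}
Let $P\to Q$ be a map of perfect rings.
\begin{enumerate}
\item
If it is an arc-cover, then $0\to P\to Q^0\to Q^1\to\cdots$ is exact.
\item
If it is a v-cover, then $Q$ is a filtered colimit of descendable perfect $P$-algebras.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (1) is contained in \cite[Proposition 8.10]{BS22}.
By \cite[Lemma 2.12]{BS17} and its proof, in (2) the ring $Q$ is a filtered colimit of base changes of perfections of h-covers between finitely generated $\Fbb_p$-algebras.
These are descendable by \cite[Theorem 11.27]{BS17}.
\end{proof}

\subsection{Angular powers}
Put $S=\Zbb[X_1^{1/p^\infty},\ldots,X_m^{1/p^\infty}]$.
For a real number $t\geq 0$, let $S^{>t}$ be the ideal spanned by the monomials of total degree greater than $t$.

\begin{definition}
Let $A$ be perfectoid and $g\in(A^\flat)^m$.
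We make $A$ an $S$-algebra by $X_i^a\mapsto(g_i^a)^\sharp$, and put $(g)^{>t}A=S^{>t}A$.
\end{definition}

If $A$ is perfect, then $(g)^{>0}A$ is the radical of $(g)$.

\begin{proposition}\label{prop:angular}
We have $\fd_S(S/S^{>t})\leq m$ and $S^{>t}\ot_SA\simeq(g)^{>t}A$.
In particular, $\fd_A(A/(g)^{>t}A)\leq m$.
\end{proposition}
\begin{proof}
Let $\kfrak_q$ be the $(\lfloor qt\rfloor+1)$-st power of the ideal $(X_1^{1/q},\ldots,X_m^{1/q})$.
The $\kfrak_q$ increase with $q$.
Each contains $S^{>t+(m+1)/q}$ and is contained in $S^{>s}$ for some $s>t$.
Since the $X_i^{1/q}$ form a regular sequence, $S/\kfrak_q$ has a finite free resolution of length $m$.
This proves the first assertion.
It also shows that $\kfrak_q\ot_SA$ is perfect, hence derived $p$-complete.
Therefore
\begin{equation}\label{eq:colim}
S^{>t}\ot_SA\simeq\varinjlim_{s>t}C_s,\qquad\text{where } C_s=(S^{>s}\ot_SA)^\wedge_p.
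\end{equation}

Fix $s$, and consider the ring
$$\Rcal=S\oplus\bigoplus_{0<a\in\Zbb[1/p]}S^{>as}U^a\subset S[U^{1/p^\infty}].$$
It is the algebra of a uniquely $p$-divisible monoid, so $\Rcal/p$ is perfect.
Teichm\"uller lifts of monomials give a map $(\Rcal\ot_SW(A^\flat))^\wedge_p\to W(\Rcal\otimes_SA^\flat)$.
It is an equivalence modulo $p$ by Proposition \ref{prop:facts} (1), and so it is an equivalence.
Reducing modulo $\xi$, we find that $\widehat\Rcal=(\Rcal\ot_SA)^\wedge_p$ is a perfectoid ring.
As $C_s$ is a direct summand of $\widehat\Rcal$, both sides of \eqref{eq:colim} are concentrated in degree $0$.

Let $z\in S^{>t}\otimes_SA$ map to $0$ in $A$.
It comes from some $z'=\sum m_i\otimes a_i\in S^{>s}\otimes_SA$ with $s>t$.
Since $\sum m_ia_i=0$, the ideal $S^{>s}$ kills $z'$.
Thus the image $\hat z\in C_s\subset\widehat\Rcal$ of $z'$ is killed by a power of each $X_i$.
As $\widehat\Rcal$ is reduced, $\hat z$ is killed by $S^{>0}$.
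On the other hand, $\hat z\in S^{>0}\widehat\Rcal$, because $S^{>s}=S^{>0}S^{>s}$.
Hence $\hat z^2=0$, so $\hat z=0$, and $z=0$ by \eqref{eq:colim}.
\end{proof}

\section{Covers of perfect rings}
Throughout this section, $P$ is a perfect ring.

\begin{definition}
Let $\nu(P)$ be the supremum of $\fd_P(P/(f)^{>t}P)$ over all tuples $f$ in $P$ and all $t\geq 0$.
\end{definition}

\begin{proposition}\label{prop:algebras}
Every perfect $P$-algebra $Q$ satisfies $\fd_PQ\leq\nu(P)$.
\end{proposition}
\begin{proof}
Put $n=\nu(P)$.
Let $b$ and $f$ be tuples in $P$, and let $\bar P=P/(b)^{>0}P$.
The ideal $(f)^{>t}P+(b)^{>0}P$ is the increasing union of the ideals $(f,b^{1/q})^{>t}P$.
So $\bar P/(f)^{>t}\bar P$ has flat dimension at most $n$, as does $\bar P$.
It follows that
\begin{equation}\label{eq:quot}
\fd_P\bigl((f)^{>t}\bar P\bigr)\leq n.
\end{equation}

Passing to a filtered colimit, we may assume that $Q=Q_1\otimes_{P_1}P$, where $P_1\to Q_1$ is the perfection of a map $P_0\to Q_0$ of finitely generated $\Fbb_p$-algebras.
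Let $\bfrak=(b)$ be a radical ideal of $P_0$.
A bar over $P$, $Q$, $P_1$ or $Q_1$ denotes the quotient by the radical of the extension of $\bfrak$.
We prove $\fd_P\bar Q\leq n$ by induction on $\dim P_0/\bfrak$.
The case of the unit ideal is trivial, and the nilradical gives the proposition.

By generic flatness and \cite[Th\'eor\`eme 5.2.2]{RG71}, there is a tuple $f\in P_0^m$ with two properties.
First, its zero locus is nowhere dense in $\Spec P_0/\bfrak$.
Second, the blow-up of $\Spec Q_0/\bfrak Q_0$ along $(f)$ is flat over the blow-up of $\Spec P_0/\bfrak$ along $(f)$.
The induction hypothesis applies to $\bar Q/(f)^{>0}\bar Q$, so it remains to show that $\fd_P((f)^{>0}\bar Q)\leq n$.

For $\sigma\subset\{1,\ldots,m\}$, put $X_\sigma=\prod_{i\in\sigma}X_i$ and
$$E_\sigma=\bigcup_{k\geq 0}X_\sigma^{-k}S^{>k\#\sigma}\subset S[1/X_\sigma].$$
This module is spanned by the monomials $X^\alpha$ of positive total degree with $\alpha_i\geq 0$ for $i\notin\sigma$.
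Such a monomial has at least one positive exponent.
Looking at one monomial at a time, we see that the \v{C}ech complex
$$0\to S^{>0}\to\prod_{\#\sigma=1}E_\sigma\to\prod_{\#\sigma=2}E_\sigma\to\cdots\to E_{\{1,\ldots,m\}}\to 0$$
is exact.
Map $X_i$ to $f_i$.
By Proposition \ref{prop:angular}, the complex $E_\sigma\ot_S\bar Q$ is a submodule of $\bar Q[1/f_\sigma]$, and similarly for $\bar P$.
The \v{C}ech complex therefore stays exact after tensoring with $\bar Q$.
So it suffices to prove $\fd_P(E_\sigma\otimes_S\bar Q)\leq n$ for $\sigma\neq\emptyset$.

The module $M=E_\sigma\otimes_S\bar P$ is a filtered colimit of modules of the form $(f)^{>t}\bar P$, so $\fd_PM\leq n$ by \eqref{eq:quot}.
Let $P_\sigma\subset\bar P_1[1/f_\sigma]$ and $Q_\sigma\subset\bar Q_1[1/f_\sigma]$ be the subalgebras generated by all $(f_j/f_i)^{1/q}$ with $i\in\sigma$.
They are the perfections of corresponding affine charts of the two blow-ups, so $Q_\sigma$ is flat over $P_\sigma$.
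The ring $P_\sigma$ acts on $M$, and
$$E_\sigma\otimes_S\bar Q=M\otimes_{P_\sigma}(P_\sigma\otimes_{\bar P_1}\bar Q_1).$$
The kernel of the surjection $P_\sigma\otimes_{\bar P_1}\bar Q_1\to Q_\sigma$ is $f_\sigma$-power torsion.
It kills $E_\sigma\otimes_S\bar Q$, which has no $f_\sigma$-torsion.
Hence $E_\sigma\otimes_S\bar Q=M\otimes_{P_\sigma}Q_\sigma$, and this has flat dimension at most $n$.
\end{proof}

\begin{theorem}\label{thm:uniform}
Let $P\to Q$ be a v-cover of perfect rings.
Then for every $k\geq 1$,
$$\fd_P\bigl(\fib(P\to Q)^{\otimes k}\bigr)\leq\nu(P)-k.$$
\end{theorem}
\begin{proof}
By Theorem \ref{thm:descent} (2), we may assume that $P\to Q$ is descendable.
Let $C$ be its cofibre.
The map $P\to Q$ splits after tensoring with $Q$, so $C^{\otimes k}\ot_PQ^j$ is a retract of $Q^{j+k}$ for all $j\geq 0$.
By Proposition \ref{prop:algebras}, it has flat dimension at most $\nu(P)$.
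Now $C^{\otimes k}$ is a retract of the finite limit $\Tot_m(C^{\otimes k}\ot_PQ^\bullet)$ for some $m$.
Hence $\fd_PC^{\otimes k}\leq\nu(P)$, and the fibre is $C[-1]$.
\end{proof}

The next lemma is needed only for power series rings.

\begin{lemma}\label{lem:pure}
If $P\to P'$ is a pure map of perfect rings, then $\nu(P)\leq\nu(P')$.
\end{lemma}
\begin{proof}
Let $L=P/(f)^{>t}P$ and $L'=P'/(f)^{>t}P'$.
Proposition \ref{prop:angular} gives $L\ot_PP'\simeq L'$.
For a $P$-module $N$, the map $N\to N\otimes_PP'$ is a pure injection.
So $\Tor_i^P(L,N)$ injects into $\Tor_i^P(L,N\otimes_PP')=\Tor_i^{P'}(L',N\otimes_PP')$.
\end{proof}

\section{Approximation of ideals}
In this section, $A\neq 0$ is a perfectoid ring, $P=A^\flat$, and $J$ is a finitely generated ideal containing $p$ such that $A$ is derived $J$-complete.
Choose a tuple $\varpi\in P^r$, with $\xi_0$ among its entries, such that $J=(\varpi^\sharp)$.
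Then $A/J=P/(\varpi)$.
The derived reductions of $A$ modulo $p$ and of $P$ modulo $\xi_0$ agree, so $P$ is derived $(\varpi)$-complete.

\subsection{Pointwise inequalities}
Let $\Mcal$ be the set of seminorms $x$ on $A$ for which $\rho(x)\coloneqq|\varpi^\sharp(x)|$ is less than $1$.
For $x\in\Mcal$, let $V_x$ be the valuation ring of a completed algebraic closure of its valued residue field.
It is a perfectoid $A$-algebra.
For $g\in P$ we put $|g(x)|=|g^\sharp(x)|$; this is the seminorm induced by $P\to V_x^\flat$.
Inequalities between absolute values are understood to hold at every point of $\Mcal$.

Put $Q=\prod_{x\in\Mcal}V_x^\flat$.
Let $\widehat Q^j$ be the derived $(\varpi)$-completion of $Q^j$, and let $B^j=(\widehat Q^j)^\sharp$.
These are perfectoid rings, and $B^0=\prod_xV_x$.

\begin{lemma}\label{lem:null}
Let $g$ be a tuple in $P$ and $t\geq 0$.
\begin{enumerate}
\item
The complex $0\to(g)^{>t}A\to(g)^{>t}B^0\to(g)^{>t}B^1\to\cdots$ is exact.
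\item
An element $h\in A$ lies in $(g)^{>t}A$ if and only if $|h|\leq|g|^s$ for some $s>t$.
The same holds with $P$ in place of $A$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first check that $P\to Q\times\prod_iP[1/\varpi_i]$ is an arc-cover.
Let $P\to V$ be a map to a valuation ring of rank at most one.
We may assume that $V$ is complete with algebraically closed fraction field.
If some $\varpi_i$ is a unit in $V$, there is nothing to prove.
Otherwise $A\to V^\sharp$ defines a point $x\in\Mcal$ and factors through $V_x$, so $P\to V$ factors through $V_x^\flat$.

Apply derived $(\varpi)$-completion to the exact complex of Theorem \ref{thm:descent} (1).
This kills every factor in which some $\varpi_i$ is inverted, so $P\to\widehat Q^\bullet$ is exact.
Taking Witt vectors and reducing modulo $\xi$, we see that $A\to B^\bullet$ is exact.
By Proposition \ref{prop:angular}, the $S$-module $S^{>t}$ has a finite flat resolution and is Tor-independent of every term of this complex.
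This proves (1).

In (2), the necessity of the inequality is clear.
Conversely, choose $a\in\Zbb[1/p]$ with $t<a\leq s$.
At each $x$, some $(g_i^a)^\sharp$ divides $h$ in $V_x$.
Hence $h\in(g)^{>t}B^0$, and (1) gives $h\in(g)^{>t}A$.
For $P$, use $\widehat Q^\bullet$ instead of $B^\bullet$.
\end{proof}

The following is the approximation lemma of \cite[Corollary 6.7]{Sch12} and \cite[Corollary 3.6.7]{KL15}.
We recall the argument of Kedlaya and Liu, which works in our generality.

\begin{lemma}\label{lem:KL}
For $f\in A$ and $N\geq 1$, there is $h\in P$ such that $\max(|f|,|p|^N)=\max(|h|,|p|^N)$.
\end{lemma}
\begin{proof}
Lift $f$ to $y_0\in W(P)$.
Inductively write $y_k=[h_k]+pz_k$, and put $y_{k+1}=[h_k]-[\xi_0]u^{-1}z_k$.
This is again a lift of $f$.
Fix $x\in\Mcal$, and let $\|\sum[a_i]p^i\|=\sup_i|a_i(x)|$ be the Gauss seminorm.

If $|p|\,\|z_k\|<|h_k|$, then $|f|=|h_k|$.
In this case $|h_{k+1}|=|h_k|\geq\|z_{k+1}\|$, so the same inequality holds for $k+1$.
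If the inequality fails, then $\|y_{k+1}\|\leq|p|\,\|y_k\|$.
Therefore either $|f|=|h_N|$, or both $|f|$ and $|h_N|$ are at most $\|y_N\|\leq|p|^N$.
So $h=h_N$ works at every $x$.
\end{proof}

\subsection{Reducing the number of generators}
For the rest of this section we assume that $d=\delta(A,J)$ is finite.
The next lemma is the main step in Coquand's proof of Kronecker's theorem \cite{Coq04}.

\begin{lemma}\label{lem:kronecker}
Let $C$ be a ring of Krull dimension at most $d$, and let $\gamma_0,\ldots,\gamma_d\in C$.
There are $c_0,\ldots,c_d\in C$ such that the elements $\gamma_i^q+c_i$ generate the unit ideal for every $q$.
\end{lemma}
\begin{proof}
By the characterization of Krull dimension in \cite{CL05}, there are $a_i,c_i\in C$ and integers $k_i\geq 0$ with
$$c_d=1+a_d\gamma_d,\qquad c_i=\gamma_{i+1}^{k_{i+1}}c_{i+1}+a_i\gamma_i\ \ (i<d),\qquad \gamma_0^{k_0}c_0=0.$$
A prime ideal containing all $\gamma_i^q+c_i$ contains $\gamma_0$ or $c_0$, hence both.
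It then contains $\gamma_1^{k_1}c_1$, hence both $\gamma_1$ and $c_1$, and so on.
In the end it contains $1$.
\end{proof}

\begin{lemma}\label{lem:reduce}
Let $g\in P^{d+1}$, and let $b$ be a tuple in $P$.
Suppose that $\psi=\max(|g|,|b|)$ satisfies $\psi\geq\rho^N$ for some $N$.
Then there is $g'\in P^{d+1}$ with $|g'|=\psi$ and $g'\equiv g$ modulo $(b^{1/p})$.
\end{lemma}
\begin{proof}
Write $b=(b_1,\ldots,b_l)$.
By induction on $l$, it is enough to find $g'\equiv g$ modulo $b_1^{1/p}$ such that $\max(|g'|,|b_2|,\ldots,|b_l|)=\psi$.

By Lemma \ref{lem:null}, the ideal $I=(g^\sharp,b^\sharp)$ contains a power of $J$.
Its generators embed $\Sigma'=\Proj\bigoplus_kI^k/JI^k$ as a closed subscheme of a projective space over $A/J=P/(\varpi)$.
We denote the coordinates by $Y_0,\ldots,Y_d,Z_1,\ldots,Z_l$.
The closed subscheme $\Sigma_I\subset\Sigma'$ of \eqref{eq:delta} has dimension at most $d$.

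Apply Lemma \ref{lem:kronecker} to the functions $\gamma_i=Y_i/Z_1$ on the chart $Z_1\neq 0$ of $\Sigma_I$.
Write $c_i=\Phi_i/Z_1^e$, where the $\Phi_i\in P[Y,Z]$ are forms of some degree $e\geq 1$.
Choose $q\geq pe$, and put $\Psi_i=Y_i^q+\Phi_iZ_1^{q-e}$.
The forms
$$\Psi_0,\ldots,\Psi_d,\ Z_2,\ldots,Z_l$$
have no common zero on $\Sigma_I$.
Indeed, this follows from Lemma \ref{lem:kronecker} where $Z_1\neq 0$, and it is clear where $Z_1=0$.
A nonempty closed subset of $\Sigma'$ has a point above a maximal ideal of $A$, and such a point lies in $\Sigma_I$.
So the forms have no common zero on $\Sigma'$ either.

Put
$$g_i'=\Psi_i(g,b)^{1/q}=g_i+\Phi_i(g,b)^{1/q}\,b_1^{1-e/q}.$$
Then $g'\equiv g$ modulo $b_1^{1/p}$, and $|g'|\leq\psi$.
Suppose that $\psi(x)\neq 0$, and let $\lambda$ be an entry of $(g,b)$ with $|\lambda(x)|=\psi(x)$.
The elements $g_i/\lambda$ and $b_j/\lambda$ of $V_x^\flat$ untilt to the coordinates of a $V_x$-point of the blow-up of $I$.
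Their residue classes are therefore the coordinates of a point of $\Sigma'$.
One of our forms does not vanish at that point.
Thus some $(g_i'/\lambda)^q$, or some $b_j/\lambda$ with $j\geq 2$, is a unit of $V_x^\flat$.
\end{proof}

\begin{theorem}\label{thm:approx}
Let $f$ be a tuple in $A$ and $0<s<1$.
There is $g\in P^{d+1}$ such that $|f|\leq|g|\leq|f|^s$.
\end{theorem}
\begin{proof}
Choose positive $\epsilon_0,\epsilon_1,\ldots\in\Zbb[1/p]$ with sum less than $1-s$, and put $t_k=1-\sum_{j<k}\epsilon_j$.
Choose positive even integers $N_0<N_1<\cdots$ with $N_k\epsilon_k^2\geq 2prk$, and put $\phi_k=\max(|f|,\rho^{N_k})$.
Since $|p|\leq\rho$, Lemma \ref{lem:KL} provides tuples $h_k$ in $P$ with $|h_k|=\phi_k$.
We construct $g^{(k)}\in P^{d+1}$ such that
\begin{equation}\label{eq:induction}
\phi_k\leq|g^{(k)}|\leq\phi_k^{t_k},\qquad g^{(k+1)}\equiv g^{(k)}\bmod(\varpi^k).
\end{equation}
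Lemma \ref{lem:reduce}, applied to the zero tuple and $h_0$, gives $g^{(0)}$.

Suppose that $g^{(k)}$ is given, and put $M=N_k\epsilon_k/2$.
We have $\phi_k=\max(|h_{k+1}|,|\varpi^{N_k}|)$.
By Lemma \ref{lem:null}, the entries of $g^{(k)}$ lie in $(h_{k+1},\varpi^{N_k})^{>t_k-\epsilon_k/2}P$.
Each monomial generating this ideal has degree greater than $t_{k+1}$ in $h_{k+1}$, or degree greater than $\epsilon_k/2$ in $\varpi^{N_k}$.
So we can write $g^{(k)}=y+w$, where the entries of $y$ lie in $(h_{k+1})^{>t_{k+1}}P$ and those of $w$ lie in $(\varpi)^{>M}P$.
In particular,
$$|y|\leq\phi_{k+1}^{t_{k+1}},\qquad |w|\leq\rho^M.$$
Let $b$ consist of all products of an entry of $h_{k+1}^{1-\epsilon_k}$ with an entry of $\varpi^{M\epsilon_k}$.
Then
$$|b|=\phi_{k+1}^{1-\epsilon_k}\rho^{M\epsilon_k}\leq\phi_{k+1}^{t_{k+1}}.$$

We claim that $\max(|y|,|b|)\geq\phi_{k+1}$.
At a point where $\phi_{k+1}\leq\rho^M$, the formula for $|b|$ gives $|b|\geq\phi_{k+1}$.
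At any other point we have $|g^{(k)}|\geq\phi_k\geq\phi_{k+1}>|w|$, and hence $|y|=|g^{(k)}|\geq\phi_{k+1}$.
This proves the claim.

Lemma \ref{lem:reduce} now gives $g^{(k+1)}$ with $|g^{(k+1)}|=\max(|y|,|b|)$ and $g^{(k+1)}\equiv y$ modulo $(\varpi^{M\epsilon_k/p})$.
Since $M\epsilon_k/p\geq k$ and $M\geq rk$, all the conditions in \eqref{eq:induction} hold.

As $P$ is derived $(\varpi)$-complete, it surjects onto $\varprojlim_kP/(\varpi^k)$.
So there is $g$ with $g\equiv g^{(k)}$ modulo $(\varpi^k)$ for all $k$.
At each point of $\Mcal$ we have $|g^{(k)}|\to|g|$ and $\phi_k\to|f|$.
The theorem follows, because $t_k>s$.
\end{proof}

\subsection{A division theorem}
For a tuple $f$ in $A$ and $t\geq 0$, define an ideal
$$\cfrak_t(f)=\{h\in A\mid |h|\leq|f|^s\text{ for some }s>t\}.$$

\begin{corollary}\label{cor:union}
The ideal $\cfrak_t(f)$ is an increasing union of ideals $(g)^{>a}A$ with $g\in P^{d+1}$.
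Hence $\fd_A(A/\cfrak_t(f))\leq d+1$.
Moreover, $\nu(P)\leq d+1$.
\end{corollary}
\begin{proof}
Given $s>t$, choose $a$ with $t<a<s$, and choose $\tau<1$ with $\tau a>t$.
Take $g\in P^{d+1}$ with $|f|\leq|g|\leq|f|^\tau$.
Lemma \ref{lem:null} gives
$$\{h\mid|h|\leq|f|^s\}\subset(g)^{>a}A\subset\{h\mid|h|\leq|f|^{\tau a}\}\subset\cfrak_t(f).$$
This proves the first assertion, and the second follows from Proposition \ref{prop:angular}.
If $f$ is a tuple in $P$, then $(f)^{>t}P$ is defined by the same inequalities, by Lemma \ref{lem:null}.
So the same argument in $P$, with Theorem \ref{thm:approx} applied to $f^\sharp$, proves the last assertion.
\end{proof}

\begin{proposition}\label{prop:skoda}
For $f\in A^m$ and every integer $k\geq 1$, we have $\cfrak_{k+m-1}(f)\subset(f)^k$.
\end{proposition}
\begin{proof}
Write $\cfrak_t=\cfrak_t(f)$.
By Corollary \ref{cor:union} and Lemma \ref{lem:null} (1), the complex $0\to\cfrak_t\to\cfrak_tB^\bullet$ is exact.

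Choose $b\in Q$ whose component at each $x$ has absolute value $|f(x)|$.
Then $f_i=b^\sharp e_i$, where $e_1,\ldots,e_m$ generate the unit ideal of $B^0$.
We claim that $\cfrak_tB^0=(b)^{>t}B^0$.
The inclusion from left to right is clear.
Conversely, let $a>t$ lie in $\Zbb[1/p]$.
Choose $\tau<1$ with $\tau a>t$, and $g$ with $|f|\leq|g|\leq|f|^\tau$.
Then the entries of $(g^a)^\sharp$ lie in $\cfrak_t$, and $(b^a)^\sharp$ lies in the ideal which they generate in $B^0$.
This proves the claim.

Regard $B^j$ as a $B^0$-algebra through one of the coface maps.
Then $\cfrak_tB^j=(b)^{>t}B^j$.
By Proposition \ref{prop:angular} in one variable, multiplication by $b^\sharp$ is a bijection $\cfrak_tB^j\to\cfrak_{t+1}B^j$.

For $t\geq m$, consider the subcomplex
\begin{equation}\label{eq:koszul}
0\to\cfrak_{t-m}\otimes\textstyle\bigwedge^mA^m\to\cdots\to\cfrak_{t-1}\otimes A^m\to\cfrak_t\to 0
\end{equation}
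of the Koszul complex of $f$.
If each $\cfrak_{t-i}$ is replaced by $\cfrak_{t-i}B^j$, it becomes isomorphic to the Koszul complex of $e$ on $\cfrak_{t-m}B^j$, which is exact.
These complexes, for $j\geq 0$, form a termwise resolution of the bounded complex \eqref{eq:koszul}.
So \eqref{eq:koszul} is exact.
In particular $\cfrak_t=(f)\cfrak_{t-1}$ for $t\geq m$, and we conclude by iterating.
\end{proof}

We can now treat seminorms which do not belong to $\Mcal$.
For a seminorm $v$ on any ring and $0<\kappa\leq 1$, put $\afrak_{v,\kappa}=\{h\mid v(h)<\kappa\}$, and put $\afrak_{v,0}=\ker v$.
We call these the \textit{valuation ideals} of the ring.

\begin{corollary}\label{cor:valideal}
Every valuation ideal $\afrak$ of $A$ satisfies $\fd_A(A/\afrak)\leq d+1$.
\end{corollary}
\begin{proof}
Let $\afrak=\afrak_{v,\kappa}$, let $f\in\afrak^m$ be a tuple of its elements, and let $0<t<1$.
For $h\in\cfrak_t(f)$ and large $q$, Proposition \ref{prop:skoda} gives $h^q\in(f)^{\lfloor qt\rfloor-m}$.
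Letting $q\to\infty$, we get $v(h)\leq v(f)^t$.
Thus $(f)\subset\cfrak_t(f)\subset\afrak$ when $t$ is close to $1$.
So $A/(f)\to A/\afrak$ factors through a module of flat dimension at most $d+1$.
The claim follows, since $A/\afrak$ is the filtered colimit of the modules $A/(f)$.
\end{proof}

\section{Weak global dimension of perfectoid rings}
We first bound $\Tor$ groups after base change to a valuation ring.
The reduction to rank one is in the spirit of \cite{BM21}.

\begin{proposition}\label{prop:val}
Let $A$ be a ring such that $\fd_A(A/\afrak)\leq n$ for every valuation ideal $\afrak$.
Let $M$ and $N$ be $A$-modules, and let $O$ be an $A$-algebra which is a valuation ring.
Then $M\ot_AN\ot_AO$ is $2n$-truncated.
\end{proposition}
\begin{proof}
Suppose first that $O$ has rank at most one, and let $v$ be the induced seminorm on $A$.
Let $K$ be the fraction field of $A/\ker v$, and let $(V,\mfrak,k)$ be the valuation ring of $v$ in $K$.
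As $O$ is flat over $V$, we may assume that $O=V$.

The fields $K$ and $k$ are flat over $A/\afrak_{v,0}$ and $A/\afrak_{v,1}$, respectively.
The module $K/\mfrak$ is the filtered union of the submodules generated by the elements $1/a$, for $a\in A\setminus\ker v$.
Such a submodule is isomorphic to $A/\afrak_{v,v(a)}$.
Hence $K$, $k$ and $K/\mfrak$ have flat dimension at most $n$ over $A$, and so do $\mfrak$ and $V$.

Put $H=\Tor_n^A(M,V)$ and $H'=\Tor_n^A(N,V)$.
The complexes $M\ot_AV$ and $N\ot_AV$ are $n$-truncated, and $\wdim V\leq 1$.
So their tensor product over $V$ is $(2n+1)$-truncated, and its homology in degree $2n+1$ is
$$\Tor_1^V(H,H')=\Tor_1^V(H_{\mathrm{tors}},H'_{\mathrm{tors}}).$$
Since $\fd_A(K/\mfrak)\leq n$, the module $\mfrak\otimes_VH=\Tor_n^A(M,\mfrak)$ injects into $\Tor_n^A(M,K)$.
It is therefore torsion-free, and its submodule $\mfrak\otimes_VH_{\mathrm{tors}}$ is zero.
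The same holds for $H'$.
Thus $H_{\mathrm{tors}}$ is a $k$-vector space, and $\Tor_1^V(k,H'_{\mathrm{tors}})=0$.
This settles the case of rank at most one.

Now let $O$ be arbitrary, and let $H=H_i(M\ot_AN\ot_AO)$ for some $i>2n$.
By the case already treated and the K\"unneth sequence, $H\ot_OO'=0$ for every $O$-algebra $O'$ which is a valuation ring of rank at most one.

Let $c\in O$ be a nonzero non-unit, and let $\qfrak$ be the radical of $cO$.
Take $O'=O_\qfrak/\bigcap_jc^jO_\qfrak$.
Since $O'/c=O_\qfrak/c$, we find that $c$ acts bijectively on $H_\qfrak$.
If $c^2h=0$ in $H$, then $h$ is thus killed by an element outside $\qfrak$.
Such an element divides $c$.
Hence $c^2h=0$ implies $ch=0$, and this is trivially true for the remaining $c\in O$.

Suppose that $0\neq h\in H$.
Its annihilator $\pfrak$ is a radical ideal, so it is prime.
Taking for $O'$ the residue field at $\pfrak$, we obtain $ah=ch'$ with $a\notin\pfrak$, $c\in\pfrak$ and $h'\in H$.
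Then $c^2h'=0$, so $ah=ch'=0$, a contradiction.
\end{proof}

The next lemma turns a bound modulo $p$ into a statement about complexes which need not be complete.

\begin{lemma}\label{lem:phantom}
Let $A$ be a derived $p$-complete ring, and let $F\in\Dcal(A)$ be bounded and derived $p$-complete.
Suppose that $F\ot_AN$ is $(-2)$-truncated for every $A/p$-module $N$.
Then for every map $F\to A$ and every $X\in\Dcal(A)$, the induced map $H_*(X\ot_AF)\to H_*(X)$ is zero.
\end{lemma}
\begin{proof}
Put $G=\fib(F\to F[1/p])$, so that $F=G^\wedge_p$.
For a module $N$ we have $G\ot_AN=F\ot_A\fib(N\to N[1/p])$.
The last factor has $p$-power torsion homology in degrees $0$ and $-1$.
Hence $\fd_AG\leq-2$, and $G$ is represented by a bounded complex of flat modules in degrees at most $-2$.
By Lazard's theorem, applied degree by degree from the top, $G$ is a directed colimit of bounded complexes $G_\lambda$ of finite free modules in degrees at most $-2$.

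Derived $p$-completion commutes with $\aleph_1$-filtered colimits.
So $F$ is a filtered colimit of complexes $(G')^\wedge_p$, where $G'$ is the colimit of a sequence of the $G_\lambda$.
We have $\Hom(G_\lambda,A)=\Hom(G_\lambda[1],A)=0$ in the derived category.
The Milnor sequence therefore gives
$$\Hom((G')^\wedge_p,A)=\Hom(G',A)=0.$$
Every class in $H_*(X\ot_AF)$ comes from some $X\ot_A(G')^\wedge_p$, so it maps to zero.
\end{proof}

\begin{theorem}\label{thm:criterion}
Let $A$ be a perfectoid ring with $\nu(A^\flat)<\infty$.
If $\fd_A(A/\afrak)\leq n$ for every valuation ideal $\afrak$, then $\wdim A\leq 2n$.
\end{theorem}
\begin{proof}
Put $P=A^\flat$.
Let $Q$ be the product of all valuation rings of the residue fields of $P$ which contain the image of $P$.
Then $P\to Q$ is a v-cover of perfect rings.
Put $D^j=(Q^j)^\sharp$, $m=\nu(P)+1$, and
$$F=\fib(A\to\Tot_mD^\bullet),\qquad\widetilde F=\fib(W(P)\to\Tot_mW(Q^\bullet)).$$
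We have $F=\widetilde F\ot_{W(P)}A$.
By \eqref{eq:tot}, we also have $\widetilde F\ot_{W(P)}P=\fib(P\to Q)^{\otimes(m+1)}$.
A module $N$ over $A/p=P/\xi_0$ thus satisfies
$$F\ot_AN\simeq\fib(P\to Q)^{\otimes(m+1)}\ot_PN,$$
and this is $(-2)$-truncated by Theorem \ref{thm:uniform}.
Lemma \ref{lem:phantom} shows that
\begin{equation}\label{eq:inj}
H_i(X)\to H_i(X\ot_A\Tot_mD^\bullet)
\end{equation}
is injective for all $X\in\Dcal(A)$ and all $i$.

Let $X$ be the derived tensor product of two $A$-modules.
By Proposition \ref{prop:facts}, the ring $D^0$ is a product of valuation rings.
Its local rings are therefore valuation rings, and $\wdim D^0\leq 1$.
Proposition \ref{prop:val} shows that $X\ot_AD^0$ is $2n$-truncated.
Hence $X\ot_AD^j=(X\ot_AD^0)\ot_{D^0}D^j$ is $(2n+1)$-truncated for $j\geq 1$.

The complex $\Tot_mD^\bullet$ has a finite filtration whose graded pieces are $D^0$ and direct summands of $D^j[-j]$ for $1\leq j\leq m$.
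So $X\ot_A\Tot_mD^\bullet$ is $2n$-truncated, and so is $X$ by \eqref{eq:inj}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:general}]
We may assume that $d=\delta(A,J)$ is finite.
By Corollaries \ref{cor:union} and \ref{cor:valideal}, Theorem \ref{thm:criterion} applies with $n=d+1$.
\end{proof}

\begin{corollary}\label{cor:perfect}
Every perfect ring $P$ satisfies $\nu(P)\leq\wdim P\leq 2\nu(P)$.
\end{corollary}
\begin{proof}
If $f$ is a tuple in a valuation ideal $\afrak$, then $(f)\subset(f)^{>t}P\subset\afrak$ for $t<1$ close to $1$.
As in Corollary \ref{cor:valideal}, this gives $\fd_P(P/\afrak)\leq\nu(P)$.
Now apply Theorem \ref{thm:criterion}.
\end{proof}

\section{Affinoid perfectoid spaces and other examples}

\subsection{Affinoid perfectoid spaces}

\begin{proof}[Proof of Theorem \ref{intro:main}]
Choose a pseudo-uniformizer $\pi$ dividing $p$ in $R^+$.
The ring $R^+$ is perfectoid and $\pi$-adically complete, and $R=R^+[1/\pi]$.
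So it suffices to show that $\delta(R^+,(\pi))\leq d$.

Let $Y$ be the blow-up of $\Spec R^+$ along a finitely generated open ideal.
Let $y_0,\ldots,y_e$ be a strict chain of specializations in the locus $\pi=0$ of $Y$.
Since $Y$ has no $\pi$-torsion, $y_0$ has a generization $\eta$ in $Y[1/\pi]=\Spec R$.
There are a valuation ring $O$ and a map $\Spec O\to Y$ sending a chain of primes $0\subset\qfrak_0\subset\cdots\subset\qfrak_e$ to $\eta,y_0,\ldots,y_e$.
Replace $O$ by $O/\bigcap_j\pi^jO$.
The localizations $O_{\qfrak_i}$ then define a chain of specializations in $\Spa(R,R^+)$.
These points are distinct, because their centres on $Y$ are the $y_i$.
Hence $e\leq d$.
\end{proof}

\begin{corollary}
Let $X$ be a rigid analytic variety of dimension $d$ over a complete non-archimedean extension of $\mathbb{Q}_p$.
On the pro-\'etale site of $X$, the $\Tor$ sheaves of any two $\widehat\Ocal_X$-modules vanish in degrees greater than $2d+2$.
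The same holds for $\widehat\Ocal_X^+$-modules.
\end{corollary}
\begin{proof}
The affinoid perfectoid objects form a basis of the site \cite[\S 4]{Sch13}.
Each is a cofiltered limit of affinoids \'etale over $X$, so it has Krull dimension at most $d$.
The $\Tor$ sheaves are the sheafifications of the $\Tor$ groups of sections on this basis.
\end{proof}

\begin{example}
Let $K$ be a perfectoid field with pseudo-uniformizer $\pi$.
\begin{enumerate}
\item
The ring $\Ocal_K\langle T_1^{1/p^\infty},\ldots,T_d^{1/p^\infty}\rangle$ contains the regular sequence $\pi,T_1,\ldots,T_d$.
Its weak global dimension therefore lies between $d+1$ and $2d+2$.
We have not determined the exact value for $d\geq 1$.
\item
Let $R$ be the ring of continuous functions $\mathbb{N}\cup\{\infty\}\to K$, so that $\Spa(R,R^\circ)$ has dimension $0$.
Multiply the function $i\mapsto\pi^i$ by the characteristic functions of the even and of the odd integers.
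The two resulting elements have product zero, and neither vanishes in the local ring of $R$ at $\infty$.
That local ring is thus not a valuation ring.
Hence $\wdim R=2$, and the bound of Theorem \ref{intro:main} is attained for $d=0$.
\end{enumerate}
\end{example}

\subsection{Absolute integral closures and power series}

\begin{proof}[Proof of Corollary \ref{intro:cor}]
(1) We may assume that $J\neq R$.
Let $R'$ be the absolute integral closure and $A$ its $J$-adic completion.
The $p$-adic completion of $R'$ is perfectoid, and hence so is $A$ \cite[\S 2.1]{CS24}.
Let $I\subset A$ be finitely generated and open.
It is extended from a nonzero ideal $I_1$ of some finite subextension $R_1\subset R'$ of $R$.

The blow-up $Y$ of $\Spec R_1$ along $I_1$ is integral, and $\dim Y\leq\dim R$ by the dimension inequality.
So the zero locus $Y_0$ of $J$ in $Y$ has dimension at most $\dim R-1$.
The scheme $\Sigma_I$ is closed in the base change of $Y_0$ along the integral map $R_1/JR_1\to A/JA$.
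Thus $\delta(A,JA)\leq\dim R-1$, and Theorem \ref{intro:general} applies.

(2) Write $T$ for $(T_1,\ldots,T_e)$, and let $A$ be the $(T)$-adic completion of $V[T^{1/p^\infty}]$.
It is a perfect local ring with the same residue field as $V$.
A finitely generated open ideal $I\subset A$ is extended from a nonzero finitely generated ideal of some $V[T^{1/q}]$.
The corresponding blow-up is an integral scheme of finite type over $V$ whose generic fibre has dimension $e$.
Its closed fibre therefore has dimension at most $e$, and it contains $\Sigma_I$ as a closed subscheme.
Hence $\delta(A,(T))\leq e$, and $\nu(A)\leq e+1$ by Corollary \ref{cor:union}.

Let $P=\bigcup_qV[[T^{1/q}]]$.
This is a perfect ring, and it is faithfully flat over $V[[T]]$.
Discarding monomials gives a linear retraction of each inclusion $V[[T^{1/q}]]\to A$, so $P\to A$ is pure.
Lemma \ref{lem:pure} and Corollary \ref{cor:perfect} now give
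$$\wdim V[[T]]\leq\wdim P\leq 2\nu(P)\leq 2e+2.\qedhere$$
\end{proof}

\begin{remark}
The proof of (2) uses the flatness of the Frobenius map.
It does not apply to $\Ocal_{\mathbb{C}_p}[[T_1,\ldots,T_e]]$, and we make no claim about that ring.
\end{remark}

\end{document}
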